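# Planting brackets in matrix products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multiply $d$ generic matrices of size $w\times w$ and take the top left entry. Can this polynomial be written as a formula of polynomial size in which every subformula is multilinear? Negative answers were known for formulas of small depth and for set-multilinear formulas. We remove both restrictions: over every field, and for $4\le w\le d$, multilinear formulas need size $d^{\Omega(\log\log w)}$. In particular, read-once oblivious branching programs are superpolynomially stronger than multilinear formulas.

The proof plants a random Dyck word in the sequence of matrices. A small formula would have to split this word into balanced pieces, and we show that it rarely can.

## 1 Introduction

Here is a game on a row of slots. One player paints the slots with $t$ colours. The other player, who cannot see the colours, writes a well-formed sequence of brackets into the row. A slot may receive several brackets or none. The painter wins if every colour collects as many opening brackets ($+$) as closing brackets ($-$).

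| Slot | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| Colour | A | A | B | B | C | C |
| First word | $+$ | $-$ | | | $++$ | $--$ |
| Second word | | $+++$ | $---$ | $++$ | $--$ | |

The painter wins against the first word. Against the second, the colours collect $3$, $-1$ and $-2$. If the heights of the word are hard to predict, the painter should seldom win.

We use a version of this game to study *iterated matrix multiplication*,
$$\mathrm{IMM}_{w,d}=\big(X^{(1)}X^{(2)}\cdots X^{(d)}\big)_{1,1},$$
where the $X^{(i)}$ are $w\times w$ matrices of distinct variables. Slots will be matrices, and colours will be the factors of a product inside a formula. The difficulty is that the painter may use several colours within one slot.

*Motivation.* The polynomial $\mathrm{IMM}$ is complete for algebraic branching programs. Divide and conquer computes it by a multilinear formula of size $(2w)^{\lceil\log d\rceil}=d^{O(\log w)}$, and whether it has formulas of polynomial size is a central question of algebraic complexity. Superpolynomial lower bounds for multilinear formulas have been available since the work of Raz [Raz09]. To our knowledge, none was known for $\mathrm{IMM}$ at unrestricted depth.

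### Our contribution

1. We prove that multilinear formulas for $\mathrm{IMM}_{w,d}$ have size $d^{\Omega(\log\log w)}$ whenever $4\le w\le d$ (Theorem 1). For $w=d=n$ this is $n^{\Omega(\log\log n)}$.

2. We determine when polynomial size is possible. For $w=w(d)\le d$, this happens exactly when $w$ is bounded (Corollary 1).

3. We separate read-once oblivious algebraic branching programs from multilinear formulas of arbitrary depth (Corollary 2).

### Background and related work

**Multilinear formulas.** Raz proved bounds of $n^{\Omega(\log n)}$ for the determinant and the permanent [Raz09], and for a polynomial with small multilinear circuits [Raz06]. Dvir, Malod, Perifel and Yehudayoff [DMPY12] did the same for a polynomial with small multilinear branching programs; see also [KS23, FLSY26]. These bounds do not transfer to $\mathrm{IMM}$. The reduction substitutes one variable for many matrix entries, which can destroy the multilinearity of a formula.

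We use Raz's rank method and the standard decomposition into products (see [SY10]). The idea that many colour changes force imbalance under a random local pairing comes from [DMPY12].

**Iterated matrix multiplication.** Nisan and Wigderson [NW97] proved lower bounds for small-depth *set-multilinear* formulas. In that model each gate is associated with a set of matrices, and each of its monomials takes exactly one entry from each matrix in the set.

For multilinear formulas, Kayal, Nair and Saha [KNS20] treated depth three. Chillara, Limaye and Srinivasan [CLS19] proved the bound $2^{\Omega(\Delta d^{1/\Delta})}$ at product-depth $\Delta\le\log d$. This is only polynomial at logarithmic depth.

The closest result is due to Tavenas, Limaye and Srinivasan [TLS22], who proved the bound $(\log w)^{\Omega(\log d)}$ for set-multilinear formulas of any depth. We borrow from them the use of variable sets of random sizes, and from [LST21] the relative rank for sets of unequal sizes. The conversion of formulas into set-multilinear ones [Raz13] is efficient only in degrees so small that the bound of [TLS22] is trivial. Our new ingredient is a way to handle products whose factors share matrices.

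**Re-pairing brackets.** The plan of the proof resembles the lower bound of Chistikov and Vyalyi [CV20] for automata. They view a computation as splitting a Dyck word into balanced sets, and study these sets through the heights at the endpoints of their intervals. They stretch the word to make the heights large. They then plant it in many places, so that any one component of the computation serves few of the plantings.

Our argument concerns formulas. We do not need their theorems on width, and we plant the word by independent random choices instead of a combinatorial design.

## 2 Basic definitions

Logarithms are binary, $[t]=\{1,\dots,t\}$, and $\|\cdot\|$ is the $\ell_1$ norm. The field is arbitrary.

**Formulas and products.** A *formula* is a binary tree with gates $+$ and $\times$, whose leaves are variables or constants. Its *size* is the number of leaves. It is *multilinear* if every gate computes a multilinear polynomial.

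A *$t$-product* is a polynomial $g=g_1\cdots g_t$ together with a colouring of all variables by $[t]$, such that $g_j$ uses only variables of colour $j$.

**Slots and profiles.** Let $2N+1\le d$. For $i\in[N]$, *slot $i$* is the set of the $w$ diagonal variables of $X^{(2i)}$. *Position $i$* lies between slots $i$ and $i+1$.

A *profile* is a sequence of integer *heights* $h_0,\dots,h_N$ in $[0,\log w]$ such that $h_0=h_N=0$ and any two adjacent nonzero heights are equal. A *plateau* is a maximal run
$$h_a=\dots=h_{b-1}=k>0.$$
It *opens* at slot $a$ and *closes* at slot $b$. The slot intervals $[a,b]$ of different plateaus are disjoint. Writing $+^k$ into slot $a$ and $-^k$ into slot $b$, for every plateau, produces a Dyck word.

**Imbalance.** The *imbalance* of a colour sequence $\varphi\colon[N]\to[t]$ is the vector $W^\varphi\in\mathbb Z^t$ given by
$$W^\varphi_j=\sum_{i:\ \varphi(i)=j}(h_i-h_{i-1}).$$
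Write $\mathbf u_1,\dots,\mathbf u_t$ for the unit vectors. Then
$$W^\varphi=\sum_{i=1}^{N-1}h_i\,\big(\mathbf u_{\varphi(i)}-\mathbf u_{\varphi(i+1)}\big).\tag{1}$$
Position $i$ is a *$j$-boundary* if exactly one of $\varphi(i),\varphi(i+1)$ equals $j$. Thus $W_j^\varphi$ is a signed sum of the heights at the $j$-boundaries.

## 3 Simple bounds on rank

This section reduces the problem to the game of the introduction. The proofs are in Appendix A.

**Claim 1.** *Let $\mu$ be a probability distribution on the variables in which no variable has mass above $4^{-t}/2$. A polynomial with a multilinear formula of size $s$ is a sum of at most $s$ $t$-products, in each of which every colour has mass at least $4^{-t}$.*

Fix a profile and a *representative* variable $e_i$ in each slot $i$. For a plateau of height $k$ with end slots $a$ and $b$, choose subsets $U_a\ni e_a$ and $U_b\ni e_b$ of these slots, each of size $2^k-1$. Any fixed rule for this choice will do. Call $U_a$ an *opening unit* and $U_b$ a *closing unit*.

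**Claim 2.** *The variables outside the units can be set to $0$ and $1$ so that $\mathrm{IMM}_{w,d}$ becomes*
$$\prod_{\text{plateaus}}\big(1+y_1z_1+\dots+y_{2^k-1}z_{2^k-1}\big),\tag{2}$$
*where in each factor the $y$'s enumerate the opening unit and the $z$'s enumerate the closing unit.*

Given a polynomial $f$, apply this substitution and form a matrix $M(f)$ as follows.

- A row is a choice of one element of $\{1\}\cup U$ for each opening unit $U$.
- A column is such a choice for each closing unit.
- The entry is the coefficient of the product of all chosen elements.

The matrix is square, of order $D=\prod_{\text{plateaus}}2^k$. The *relative rank*
$$\rho(f)=\operatorname{rank}M(f)/D$$
is subadditive and at most $1$. By (2), $\rho(\mathrm{IMM}_{w,d})=1$.

For a $t$-product, let $\chi(i)$ denote the colour of $e_i$.

**Claim 3.** *Let $g$ be a $t$-product. Let $E$ be a set of slots that includes every slot whose unit has more than one colour. Then*
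$$\rho(g)\le\sum_\varphi 2^{-\|W^\varphi\|/2},$$
*where $\varphi$ ranges over the $t^{|E|}$ colour sequences that agree with $\chi$ outside $E$.*

**Remark 1.** A plateau of height $1$ has one-variable units, which cannot have two colours, but it creates little imbalance. A high plateau creates more imbalance, but its units can be shared between factors. Our word uses both kinds.

## 4 Random Dyck words

In this section, in Lemma 1, and in Appendices B and C, we assume that
$$w=2^H,\qquad H_0\le H\le t,\qquad d\ge 2^{120t},\tag{3}$$
where $H$ and $t$ are integers and $H_0$ is a sufficiently large absolute constant. Put
$$m=8^t,\qquad T=2^{100t},\qquad K=\lceil\sqrt t\,\rceil,$$
$$L_k=2^{110t}\,t^{6(k-1)}\quad(k\in[K]),\qquad N=2mL_K.$$
Since $t$ is large, $L_K\le2^{111t}$, and hence $2N+1\le d$.

**Overview.** The word alternates between high *ridges* and low *valleys*. A valley tests the slots at its two ends. If one of these slots is shared between colours, the valley is very likely to contain many colour changes. The length of a valley is chosen at a random scale. This prevents the painter from placing just a few colour changes inside it.

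**The layout.** Divide the slots into $m$ consecutive *cells* of $2L_K$ slots each. Choose the following uniformly and independently:

- a representative $e_i$ in every slot $i$;
- a slot $a_c$ in the second half of every cell $c$;
- a scale $k_c\in[K]$ for every cell $c$.

These choices form the *layout*. Put $b_c=a_c-L_{k_c}$, which is also a slot of cell $c$.

*Valley $c$* consists of the positions $b_c\le i<a_c$. Its *walls* are the slots $b_c$ and $a_c$. All its positions except the first and the last are *free*. For $c<m$, *ridge $c$* consists of the positions $a_c\le i<b_{c+1}$.

**The heights.** Each free position receives a uniform height in $\{0,1\}$. All positions of ridge $c$ receive a common height $R_c$, uniform in $[H]$. These choices are independent, and all other heights are $0$. The result is a profile. Every unit outside the walls consists of a single representative.

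**Good layouts.** Let $\mu$ be the distribution of $e_{b_c}$ for a random layout and a uniform $c\in[m]$. No variable has mass above $1/m\le4^{-t}/2$, so Claim 1 applies to $\mu$.

Fix a $t$-product $g$ in which every colour has $\mu$-mass at least $4^{-t}$. Boundaries will refer to its sequence $\chi$. A slot is *$j$-mixed* if some but not all of its variables have colour $j$. Call valley $c$

- *blind* if, for some $j$, one of its walls is $j$-mixed and the valley contains at most $T$ $j$-boundaries;
- *faint* if, for $j=\chi(a_c)$, it contains at least one and at most $t^3$ $j$-boundaries;
- *critical* if $c<m$ and $\chi(b_{c+1})\notin\{\chi(b_1),\dots,\chi(b_c)\}$.

Whether a valley is blind or faint depends only on the choices made in its own cell.

**Claim 4.** *Each valley is blind with probability at most $2^{-4t}$, and faint with probability at most $2/\sqrt t$.*

A layout is *good* for $g$ if it has the following properties.

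- **(G1)** Every colour occurs among $\chi(b_1),\dots,\chi(b_m)$.
- **(G2)** At most $t/\log t$ valleys are blind.
- **(G3)** At most $t/4$ valleys are both critical and faint.

**Claim 5.** *The layout fails to be good with probability at most $4^t\,t^{-t/16}$.*

Both claims are proved in Appendix B.

## 5 Lower bound

**Theorem 1.** *There is an absolute constant $\gamma>0$ such that, over every field and for all $4\le w\le d$, every multilinear formula for $\mathrm{IMM}_{w,d}$ has size at least $d^{\gamma\log\log w}$.*

The main step is the following estimate.

**Lemma 1.** *For every layout that is good for $g$, the expectation of $\rho(g)$ over the heights is at most $24^tH^{-t/8}$.*

**Proof idea for Lemma 1.** (The full proof is in Appendix C.) Call a colour $j$ *busy* if some valley contains more than $T$ $j$-boundaries.

If many colours are busy, the valleys alone produce a very large imbalance. It outweighs all the ridges, however their units are coloured.

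If few colours are busy, we multiply their factors together into one factor. After that, only walls of blind valleys can have two colours, and there are few such walls. Most of the other colours receive an unpredictable contribution near their first appearance, from either a ridge or a valley.

**Proof of Theorem 1.** Let $s$ be the size of the formula. Put
$$t=\lfloor(\log d)/120\rfloor,\qquad H=\lfloor(\log w)/120\rfloor.$$
If $H<H_0$, then $\log\log w$ is bounded. In this case the trivial bound $s\ge d$ suffices, provided $\gamma$ is small enough.

Otherwise, set to zero all entries outside the top left $2^H\times2^H$ corners of the matrices. We obtain a multilinear formula of size $s$ for $\mathrm{IMM}_{2^H,d}$, and (3) holds for this smaller width.

By Claim 1, applied with the distribution $\mu$ of Section 4, this polynomial is a sum of at most $s$ $t$-products in which every colour has mass at least $4^{-t}$. The products are fixed before the layout and the heights are drawn. By Claim 5 and Lemma 1, each of them satisfies
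$$\mathbb E\,\rho(g)\le4^tt^{-t/16}+24^tH^{-t/8}\le28^tH^{-t/16}\le H^{-t/32},$$
as long as $H_0\ge28^{32}$. Their sum always has relative rank $1$, so $s\ge H^{t/32}$.

Finally, $t\ge(\log d)/240$ and $\log H\ge\frac12\log\log w$, where $w$ is the original width. ∎

Together with the divide-and-conquer formula, the theorem gives an exact threshold.

**Corollary 1.** *Let $w(d)\le d$. The polynomials $\mathrm{IMM}_{w(d),d}$ have multilinear formulas of size $d^{O(1)}$ if and only if $w(d)$ is bounded.*

## 6 An application: Read-once oblivious branching programs

A multilinear *read-once oblivious algebraic branching program* (ROABP) of width $r$ is an expression
$$\alpha^{\mathsf T}A_1(x_1)\cdots A_n(x_n)\,\beta.$$
Here $\alpha$ and $\beta$ are constant vectors, and $A_i$ is an $r\times r$ matrix whose entries are affine functions of the single variable $x_i$. Unlike the programs in [DMPY12], an ROABP reads the variables in one fixed order.

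**Corollary 2.** *Over every field there are explicit polynomials in $n$ variables that have ROABPs of width $2n^{1/3}$ and require multilinear formulas of size $n^{\Omega(\log\log n)}$.*

*Proof.* Take $\mathrm{IMM}_{w,w}$ and $n=w^3$. The program keeps two vectors $p$ and $q$ of length $w$. Initially $p=(1,0,\dots,0)$ and $q=0$. It reads the matrices in order, one entry at a time. On the entry $x_{uv}$ it adds $p_ux_{uv}$ to $q_v$. After the last entry of a matrix it replaces $(p,q)$ by $(q,0)$. Its output is $p_1$. This is an ROABP of width $2w$, and Theorem 1 gives the lower bound. ∎

## 7 Open problems

We have not determined the exact size of multilinear formulas for $\mathrm{IMM}_{w,d}$. It lies between $d^{\Omega(\log\log w)}$ and $d^{O(\log w)}$. A better lower bound would also improve the set-multilinear bound of [TLS22].

A second question is whether Corollary 2 holds for polynomials that have small ROABPs in *every* variable order. Such polynomials have small rank under every partition of the variables, so our measure does not apply to them.

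## Appendix A. Proofs for Section 3

### A.1 Proof of Claim 1

A multilinear formula can be made *syntactically* multilinear without increasing its size [Raz09]. This means that no variable occurs in both subformulas of a product gate. Assume that the formula has this property.

Working from the root down, give each gate a set of variables that contains all variables of its subformula. The root receives all variables. The children of a sum gate inherit its set. The set of a product gate is partitioned between its two children.

Now expand the formula from the root. At a sum gate, expand both children. At a product gate, expand a child whose set has the larger mass, and keep the other child as a factor. This writes the polynomial as a sum of at most $s$ terms, one for each leaf reached.

Consider one term. List the sets of its kept factors in order from the root. Follow them by the singletons that make up the set of the leaf. This gives a partition $P_1,\dots,P_q$ of all variables. A leaf uses at most one variable, so the term is a product of polynomials on the separate parts.

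Put $\mu_i=\mu(P_{i+1}\cup\dots\cup P_q)$, so that $\mu_0=1$ and $\mu_q=0$. If $\mu_{i-1}\ge4^{-t}$, then $\mu_i\ge\mu_{i-1}/2$. For a kept factor this holds because we expanded the heavier child. For a singleton it holds by the assumption on $\mu$.

For $0\le j<t$, let $i_j$ be the least index with $\mu_{i_j}\le4^{-j}$. Then $\mu_{i_j}\ge4^{-j}/2$. Put $i_t=q$, and give colour $j$ to the parts $P_i$ with $i_{j-1}<i\le i_j$. This colour has mass at least
$$4^{-(j-1)}/2-4^{-j}=4^{-j}\ge4^{-t}.\qquad∎$$

### A.2 Proof of Claim 2

Make all matrices $X^{(2i)}$ with $i\in[N]$ diagonal. Replace the matrices after $X^{(2N+1)}$ by the identity. Let $\mathbf 1$ be the all-ones column vector.

Consider a plateau with end slots $a$ and $b$. In each of these two slots, keep the unit, set one further variable to $1$, and set the rest to $0$. This is possible because $2^k\le w$.

Replace $X^{(2a+1)}$ by a permutation matrix that matches the coordinates of $U_a$ with those of $U_b$, and matches the two entries equal to $1$. Replace all other matrices strictly between $X^{(2a)}$ and $X^{(2b)}$ by the identity. Then
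$$\mathbf 1^{\mathsf T}X^{(2a)}\cdots X^{(2b)}\mathbf 1=1+\sum_u y_uz_u.$$

For a slot $i$ outside all the intervals $[a,b]$, put $X^{(2i)}=\operatorname{diag}(1,0,\dots,0)$. Then $\mathbf 1^{\mathsf T}X^{(2i)}\mathbf 1=1$.

Replace every remaining odd-numbered matrix by $\mathbf 1\mathbf 1^{\mathsf T}$. This includes $X^{(1)}$ and $X^{(2N+1)}$. The whole matrix product is now the polynomial (2) times $\mathbf 1\mathbf 1^{\mathsf T}$. ∎

### A.3 Proof of Claim 3

First suppose that each unit $U_i$ has a single colour $\varphi(i)$. Let $p_j$ and $q_j$ be the numbers of pluses and minuses in the slots $i$ with $\varphi(i)=j$. Then
$$W_j^\varphi=p_j-q_j,\qquad \sum_jp_j=\sum_jq_j=\log D.$$
Up to the order of rows and columns, $M(g)$ is a Kronecker product of $t$ matrices, the $j$th of size $2^{p_j}\times2^{q_j}$. Therefore
$$\operatorname{rank}M(g)\le\prod_j2^{\min(p_j,q_j)}=D\cdot2^{-\|W^\varphi\|/2}.\tag{4}$$

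In the general case, regard the element $1$ of $\{1\}\cup U_i$ as having colour $\chi(i)$. An entry of $M(g)$ chooses one element for each unit. The colours of these elements define a sequence $\varphi$, where we put $\varphi(i)=\chi(i)$ at slots without a unit. This sequence agrees with $\chi$ outside $E$.

The entries with a given $\varphi$ form a submatrix, because opening units constrain only the row and closing units constrain only the column. These submatrices partition $M(g)$. Hence the rank of $M(g)$ is at most the sum of their ranks.

Fix $\varphi$. In each unit $U_i$, set to zero the variables whose colour differs from $\varphi(i)$. This leaves the submatrix for $\varphi$ unchanged. No factor depends on those variables any longer, so we may recolour them with $\varphi(i)$. Every unit now has a single colour, and (4) bounds the rank of the submatrix. Summing over $\varphi$ proves the claim. ∎

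## Appendix B. Proofs for Section 4

### B.1 A counting argument

**Claim 6.** *Let $Q\subseteq\mathbb Z$, and let $r\ge0$ and $1\le\ell\le L$ be integers. Let $a$ be uniform in an interval of integers whose cardinality is a multiple of $L$. Then*
$$\Pr\big[\,Q\cap[a-\ell,a)\ne\varnothing\ \text{ and }\ |Q\cap[a-L,a)|\le r\,\big]\le\frac{(r+1)\ell}{L}.$$

*Proof.* Cut the range of $a$ into blocks $[p,p+L)$. Suppose that the event holds for some $a\ge p+\ell$ in such a block. Then
$$[a-\ell,a)\subseteq[p,a)\subseteq[a-L,a).$$
So $a$ is one of the $\ell$ integers that follow one of the first $r$ elements of $Q\cap[p,\infty)$. This allows at most $r\ell$ values of $a$. The block has only $\ell$ further values with $a<p+\ell$. ∎

By reflection, the same bound holds for intervals that extend to the right of a uniform point.

### B.2 Proof of Claim 4

We omit the index $c$.

**Blind valleys.** Fix the scale $k$ and a colour $j$. Let $A$ be the event that slot $a$ is $j$-mixed and that $[b,a-1)$ contains at most $T$ $j$-boundaries.

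Given $a$, this event does not depend on $e_a$. When it holds, at least one of the $w$ choices of $e_a$ makes position $a-1$ a $j$-boundary. Hence $\Pr[A]\le w\Pr[A']$, where $A'$ is the event that $a-1$ is a $j$-boundary and that $[a-L_k,a)$ contains at most $T+1$ $j$-boundaries.

To bound $\Pr[A']$, condition on all representatives. This fixes the set of $j$-boundaries and leaves $a$ uniform among $L_K$ consecutive slots. Since $L_k$ divides $L_K$, Claim 6 with $\ell=1$ gives $\Pr[A']\le(T+2)/L_k$.

For fixed $k$, the slot $b$ is also uniform among $L_K$ consecutive slots. So the reflected argument applies to the other wall. Summing over both walls and all colours, we find that the valley is blind with probability at most
$$\frac{2tw(T+2)}{L_1}\le4t\cdot2^{-9t}\le2^{-4t}.$$

**Faint valleys.** Fix $a$ and the representatives, and consider the set of scales at which the valley would be faint. The probability that $k$ is the largest element of this set is at most $1/K$.

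Suppose instead that the valley is faint at scale $k$ and would also be faint at a larger scale. Then $k<K$. Moreover, for some colour $j$, the interval $[a-L_k,a)$ contains a $j$-boundary, while $[a-L_{k+1},a)$ contains at most $t^3$ of them.

For fixed $j$, $k$ and representatives, Claim 6 bounds the probability of this last event over $a$ by $(t^3+1)/t^6$. The total probability of being faint is therefore at most
$$\frac1K+\frac{t(t^3+1)}{t^6}\le\frac2{\sqrt t}.\qquad∎$$

### B.3 Proof of Claim 5

**(G1).** By the definition of $\mu$, every colour $j$ satisfies
$$\sum_c\Pr[\chi(b_c)=j]\ge m\cdot4^{-t}=2^t.$$
The cells are independent. So some colour is missed with probability at most $t\exp(-2^t)\le t^{-t}$.

**(G2).** By independence and Claim 4, the probability that at least $u$ valleys are blind is at most $(m2^{-4t})^u=2^{-tu}$. Thus (G2) fails with probability at most $2^{-t^2/\log t}\le t^{-t}$.

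**(G3).** Call $c<m$ a *candidate* if
$$\chi(b_{c+1})\notin\{\chi(b_1),\dots,\chi(b_{c-1})\}.$$
Every critical valley is a candidate. Distinct candidates of the same parity have distinct colours $\chi(b_{c+1})$. So there are at most $t$ candidates of each parity.

Fix a parity. Reveal all cells of the other parity, and then reveal the cells of the fixed parity from left to right. Whether $c$ is a candidate is known before cell $c$ is revealed. Conditioned on everything revealed earlier, valley $c$ is faint with probability at most $p=2/\sqrt t$.

The number of faint candidates of this parity is therefore stochastically dominated by a binomial variable with parameters $t$ and $p$. It exceeds $t/8$ with probability at most $2^tp^{t/8}$. Taking both parities into account, (G3) fails with probability at most $2^{1+9t/8}\,t^{-t/16}$.

The three bounds add up to at most $4^tt^{-t/16}$. ∎

## Appendix C. Proof of Lemma 1

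Fix a good layout. From now on only the heights are random.

### C.1 Independent contributions to the imbalance

Let $\varphi$ be any colour sequence. In (1), group the free positions $i$ with $\varphi(i)\ne\varphi(i+1)$ according to the pair $\{\varphi(i),\varphi(i+1)\}$. The terms along each ridge telescope. We obtain
$$W^\varphi=\sum_{j<j'}Z_{jj'}\,(\mathbf u_j-\mathbf u_{j'})+\sum_{c<m}R_c\,\big(\mathbf u_{\varphi(a_c)}-\mathbf u_{\varphi(b_{c+1})}\big).\tag{5}$$
Here $Z_{jj'}$ is a signed sum of the fair bits in its group. All the coefficients $Z_{jj'}$ and $R_c$ are independent. The first sum does not depend on the values of $\varphi$ at the walls, because no free position is adjacent to a wall.

Call a term $Z(\mathbf u_j-\mathbf u_{j'})$ an *$\eta$-link* if $j\ne j'$ and $Z$ takes each value with probability at most $\eta$. The link *touches* the colours $j$ and $j'$. There are two sources of links.

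- **Ridges.** A ridge with $\varphi(a_c)\ne\varphi(b_{c+1})$ is a $(1/H)$-link.
- **Valleys.** Suppose that at least $r-1$ free positions are $j$-boundaries, where $r\ge t$. Then some group involving $j$ has $n\ge(r-1)/(t-1)\ge r/t$ positions. Its coefficient is a shifted binomial variable, which takes each value with probability at most $1/\sqrt n$. So a $\sqrt{t/r}$-link in the first sum touches $j$.

A valley has only two positions that are not free. Hence the second case applies whenever a valley contains more than $r$ $j$-boundaries.

**Claim 7.** *Let $W$ be a sum of terms $Z(\mathbf u_j-\mathbf u_{j'})$ with independent coefficients. Suppose that at least $q$ colours are touched by $\eta$-links, where $\eta\le1$. Then $\Pr[W=v]\le\eta^{q/2}$ for every vector $v$.*

*Proof.* View the $\eta$-links as edges of a graph on the colours. A spanning forest of this graph has at least $q/2$ edges. The vectors $\mathbf u_j-\mathbf u_{j'}$ of these edges are linearly independent over $\mathbb R$.

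Condition on all coefficients outside the forest. The equation $W=v$ then allows at most one value for each coefficient in the forest. ∎

Let $J$ be the set of busy colours, that is, the colours $j$ for which some valley contains more than $T$ $j$-boundaries of $\chi$.

### C.2 Many busy colours

Suppose that $|J|>t/4$. Let $E$ be the set of all $2m$ walls, and let $W^0$ be the first sum in (5) for the sequence $\chi$.

Every $\varphi$ that agrees with $\chi$ outside $E$ satisfies $\|W^\varphi-W^0\|\le2mH$. Put $B=16^t$. Claim 3 gives
$$\rho(g)\le t^{2m}\,2^{mH}\,2^{-\|W^0\|/2}\le2^{B-\|W^0\|/2}.\tag{6}$$

Every busy colour is touched by an $\eta$-link of $W^0$, with $\eta=\sqrt{t/T}\le2^{-48t}$. By Claim 7, the vector $W^0$ takes each value with probability at most $\eta^{t/8}\le2^{-6t^2}$.

There are at most $(8B+1)^t\le2^{5t^2}$ integer vectors of norm at most $4B$. Hence
$$\Pr\big[\|W^0\|\le4B\big]\le2^{-t^2}.$$
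On this event we use $\rho(g)\le1$, and otherwise we use (6). Since $H\le t$, we get
$$\mathbb E\,\rho(g)\le2^{-t^2}+2^{-B}\le H^{-t/8}.$$

### C.3 Few busy colours

Suppose that $|J|\le t/4$. If $J$ is nonempty, merge its colours into one of them and multiply the corresponding factors together. The polynomial $g$ is still a $t$-product, with the factor $1$ for each vacated colour. Let $\chi'$ be its new colour sequence. For $j\notin J$, the merging changes neither the $j$-boundaries nor the $j$-mixed slots.

Let $E$ be the set of walls that contain more than one colour after the merging. This set does not depend on the heights, and it includes every slot whose unit has more than one colour.

A wall in $E$ is $j$-mixed for some $j\notin J$. Since $j$ is not busy, the valley of this wall is blind. By (G2),
$$|E|\le 2t/\log t,\qquad\text{and so}\qquad t^{|E|}\le4^t.$$

Fix a sequence $\varphi$ that agrees with $\chi'$ outside $E$. We show that at least $t/4$ colours are touched by $(1/H)$-links in (5).

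By (G1), there are exactly $t-1$ critical valleys $c$, and their colours $j=\chi(b_{c+1})$ are distinct. Discard a critical valley $c$ in each of the following cases:

- it is faint, which by (G3) excludes at most $t/4$ valleys;
- its colour $j$ lies in $J$, which excludes at most $t/4$ valleys;
- $a_c$ or $b_{c+1}$ lies in $E$, which excludes at most $|E|$ valleys.

At least $t/2-1-2t/\log t\ge t/4$ valleys remain. Let $c$ be one of them, and let $j=\chi(b_{c+1})$.

If $\chi(a_c)\ne j$, then $\varphi(a_c)\ne j=\varphi(b_{c+1})$. So ridge $c$ is a $(1/H)$-link that touches $j$.

If $\chi(a_c)=j$, note that $\chi(b_c)\ne j$, because $c$ is critical. So valley $c$ contains a $j$-boundary of $\chi$. As the valley is not faint, it contains more than $t^3$ of them. Those at free positions are also $j$-boundaries of $\varphi$. Hence $j$ is touched by a $(1/t)$-link, which is also a $(1/H)$-link.

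Claim 7 now gives $\Pr[W^\varphi=v]\le H^{-t/8}$ for all $v$. Since $\sum_{z\in\mathbb Z}2^{-|z|/2}<6$, it follows that
$$\mathbb E\,2^{-\|W^\varphi\|/2}\le H^{-t/8}\sum_{v\in\mathbb Z^t}2^{-\|v\|/2}\le6^tH^{-t/8}.$$
Finally, apply Claim 3 to the merged product and sum over the at most $4^t$ sequences $\varphi$. This yields $\mathbb E\,\rho(g)\le24^tH^{-t/8}$, which proves Lemma 1. ∎
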